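\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\eps}{\varepsilon}

\title[Absolutely Continuous Spectrum and $\mathcal{R}$-limits]{Absolutely Continuous Spectrum and $\mathcal{R}$-limits on Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy

\begin{abstract}
By a theorem of Last and Simon, the absolutely continuous spectrum of a half-line Schr\"odinger operator is inherited by its right limits. We determine the graphs of bounded degree on which the $\cR$-limits account for the absolutely continuous spectrum of every Jacobi operator: they are exactly the graphs containing no subdivision of the infinite binary tree. For Schr\"odinger operators the same criterion is proven on trees and on the lattices $\Z^n$. For every $n\geq2$ we also construct a limit-periodic Schr\"odinger operator on $\Z^n$ with purely absolutely continuous spectrum, almost all of whose $\cR$-limits have pure point spectrum. Hence, unlike in dimension one, the absolutely continuous spectrum of an almost periodic operator need not be constant on its hull.
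\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}

The subject of this paper is the absolutely continuous spectrum of Jacobi operators
\begin{equation}\label{eq:H}
(H\psi)(v):=\sum_{u\sim v}a(u,v)\psi(u)+W(v)\psi(v),\qquad \psi\in\ell^2(G),
\end{equation}
on an infinite connected graph $G$ of bounded degree. The symmetric weights $a\geq0$ and the real potential $W$ are bounded. Schr\"odinger operators are the case $a\equiv1$.

\medskip

Neither the essential nor the absolutely continuous spectrum changes when $H$ is modified on a finite set, so both should be visible at infinity. For the essential spectrum this is made precise by the set $\cR(H)$ of $\cR$-limits, the local limits of $H$ along vertices going to infinity. The formula
\[
\sigma_{\rm ess}(H)=\bigcup_{H'\in\cR(H)}\sigma(H')
\]
holds on $\Z^n$ \cite{LS06} and on all graphs with property A \cite{SW17}, but not on every graph \cite{BDE18}. Beckus and Eliaz \cite{BE20} proved it, together with a version for bounded generalized eigenfunctions, under uniform sub-exponential growth.

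\medskip

Right limits were originally introduced to study the absolutely continuous spectrum. Last and Simon \cite{LS99} showed that $\sigma_\ac(H)\subseteq\sigma_\ac(H')$ for every right limit $H'$ of a Schr\"odinger operator $H$ on $\N$. Already on $\Z$ this cannot hold for every $\cR$-limit, since the two half-lines are unrelated. Their theorem does have two consequences on $\Z$ which make sense more generally. The first is the inclusion
\begin{equation}\label{eq:LS}
\sigma_\ac(H)\subseteq\overline{\bigcup_{H'\in\cR(H)}\sigma_\ac(H')}.
\end{equation}
The second, also due to Kotani \cite{Ko97}, is that all operators in the hull of an almost periodic potential have the same absolutely continuous spectrum. To the best of our knowledge, it was not known whether either statement holds on $\Z^n$ for $n\geq2$.

\medskip

We prove that \eqref{eq:LS} holds for all Jacobi operators on $G$ if and only if $G$ contains no subdivision of the infinite binary tree, see Theorem~\ref{thm:main}. If $G$ is a tree with uncountably many ends, or $G=\Z^n$ with $n\geq2$, then \eqref{eq:LS} fails already for Schr\"odinger operators, see Theorem~\ref{thm:schr}. The second statement fails in every dimension $n\geq2$: one limit-periodic hull can contain an operator with purely absolutely continuous spectrum while almost all of its members have pure point spectrum, see Theorem~\ref{thm:hull}.

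\medskip

The theorem of Last and Simon was strengthened by Remling \cite{Re11}, who showed that right limits are reflectionless on the absolutely continuous spectrum. The extensions we know of keep a one-dimensional structure. They concern radial trees \cite{BF09} and matrix-valued potentials \cite{Ac26}; see also \cite{BST26} for transfer matrix criteria for finite hopping operators. On the line, weights with $\liminf a=0$ or growing barriers on both sides exclude absolutely continuous spectrum \cite{Do78,SS89}. The corresponding results in higher dimension assume that the barriers are thick compared with the size of their surface \cite{HK00}. That the point spectrum and the singular continuous spectrum can vary over an almost periodic hull is well known \cite{JS94}.

\medskip

Our positive result follows the flow of probability through small cuts of the graph. It uses the asymptotic projections of Davies and Simon \cite{DS78}, and it is related in spirit to \cite{BJLP16}. The counterexamples on trees send different energies towards different ends. They are obtained by deforming Duarte's solution of the inverse eigenvalue problem on a tree \cite{Du89} with the help of the Brouwer degree, a classical tool for such problems \cite{Fr77}. On $\Z^n$ we use the known fact that convolutions of singular spectral measures can be absolutely continuous, see e.g.\ \cite{Si96}. The two factors are built on alternating scales, a device familiar from Liouville constructions in dynamics \cite{Fa02}. The localization argument rests on the Kunz--Souillard bound, which was applied to limit-periodic potentials by Damanik and Gorodetski \cite{DG16}.

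\subsection{Organisation}
Section~\ref{sec:MainRes} contains the definitions and the three theorems, and Section~\ref{sec:Exam} illustrates the criterion. Theorem~\ref{thm:main} is proven in Section~\ref{sec:Char}. The tree case of Theorem~\ref{thm:schr} occupies Section~\ref{sec:Trees}. Its lattice case and Theorem~\ref{thm:hull} are proven in Section~\ref{sec:Lattice}.

\section{Setting and main results}
\label{sec:MainRes}

Graphs are undirected, without loops or multiple edges. A graph $G$ with vertex set $V(G)$ is {\em $d$-bounded} if all degrees are at most $d$. We write $B_r(v)$ for the ball of radius $r$ around $v$, $\sharp S$ for the cardinality of a set $S$, and $|K|$ for the Lebesgue measure of $K\subseteq\R$. A {\em ray} is a one-sided infinite path without repeated vertices. Schr\"odinger operators are written as $A_G+W$, where $A_G$ is the adjacency operator. Using the graph Laplacian instead gives the same class, as the degree can be absorbed into $W$.

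\medskip

For an operator \eqref{eq:H}, let $\mu_v$ be the spectral measure of $\delta_v$. Denote by $\Sigma_\ac(H)$ the set of energies at which the absolutely continuous part of some $\mu_v$ has positive density. It is defined up to Lebesgue null sets, and inclusions between such sets are understood accordingly. Its essential closure is $\sigma_\ac(H)$.

\begin{definition}[\cite{BDE18,BE20}]
A Jacobi operator $H'$ on a connected rooted graph $(G',v')$ is an {\em $\cR$-limit} of $H$ along $v_k\in V(G)$ if $v_k$ leaves every finite set and the following holds for each $r$. For large $k$ there are rooted isomorphisms $B_r(v_k)\to B_r(v')$ under which the weights and the potential of $H$ converge to those of $H'$.
\end{definition}

By a diagonal argument, every sequence going to infinity has a subsequence along which an $\cR$-limit exists. Along it, $\mu_{v_k}$ converges weakly to the spectral measure of $\delta_{v'}$ for $H'$, because the moments converge. The weights of $H'$ may vanish even if those of $H$ are positive.

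\begin{definition}
A graph {\em contains a binary tree} if it has a subgraph which is a rooted tree with the following properties. Every vertex has one or two children, and every ray from the root meets infinitely many vertices with two children. These are called {\em branching vertices}.
\end{definition}

No bound is imposed on the distance between successive branching vertices.

\begin{theorem}\label{thm:main}
For an infinite, connected, $d$-bounded graph $G$ the following are equivalent.
\begin{itemize}
\item[(a)] $G$ contains no binary tree.
\item[(b)] Every Jacobi operator $H$ on $G$ has countably many $\cR$-limits $H'_j$ such that $\Sigma_\ac(H)\subseteq\bigcup_j\Sigma_\ac(H'_j)$.
\item[(c)] The inclusion \eqref{eq:LS} holds for every Jacobi operator on $G$ with positive weights.
\end{itemize}
If $G$ contains a binary tree, then some Jacobi operator $H$ on $G$ with positive weights satisfies $[0,1]\subseteq\Sigma_\ac(H)$ although all its $\cR$-limits are multiplication operators.
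\end{theorem}

In the last assertion the weights tend to zero at infinity. The next result shows that the failure of \eqref{eq:LS} is not caused by this degeneration.

\begin{theorem}\label{thm:schr}
Let $G$ be a $d$-bounded tree containing a binary tree, or let $G=\Z^n$ with $n\geq2$. Then there are a Schr\"odinger operator $H$ on $G$ and $E_0\in\R$ such that $H$ has absolutely continuous spectrum in $(E_0,\infty)$, while no $\cR$-limit of $H$ has.

On a tree one can achieve that $\Sigma_\ac(H)$ contains an interval above $E_0$, while the spectrum of each $\cR$-limit has at most one point above $E_0$.
\end{theorem}

Consequently, \eqref{eq:LS} holds for all Schr\"odinger operators on a $d$-bounded tree exactly if the tree has countably many ends, and on $\Z^n$ exactly if $n=1$. We do not know whether every $d$-bounded graph containing a binary tree carries a counterexample with $a\equiv1$.

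\medskip

A potential on $\Z^n$ is {\em limit-periodic} if it is a uniform limit of periodic potentials. Its {\em hull}, the uniform closure of its translates, is a compact group and carries the Haar measure. The $\cR$-limits of $A_{\Z^n}+W$ are the operators with potential in the hull of $W$.

\begin{theorem}\label{thm:hull}
For every $n\geq2$ and $\eps>0$ there is a limit-periodic $W:\Z^n\to[0,\eps]$ with the following properties.
\begin{itemize}
\item[(a)] The spectrum of $H=A_{\Z^n}+W$ is purely absolutely continuous.
\item[(b)] Almost every $H'\in\cR(H)$ has pure point spectrum and satisfies
\[
\sup_{t\in\R}\big|\langle\delta_x,e^{-itH'}\delta_0\rangle\big|\leq C_{H'}\,e^{-\sqrt{\|x\|_1}},\qquad x\in\Z^n.
\]
\end{itemize}
\end{theorem}

The operators without eigenvalues, and those without absolutely continuous spectrum, form $G_\delta$ subsets of the hull \cite{Si95}. By Theorem~\ref{thm:hull} both contain a dense orbit. So a generic $\cR$-limit has purely singular continuous spectrum, and all three pure spectral types occur in one hull.

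\section{Examples}
\label{sec:Exam}

\subsection{Strips and Cayley graphs}
A binary tree contains infinitely many disjoint rays. Hence Theorem~\ref{thm:main}(b) applies whenever $\liminf_r\sharp B_r(v)/r<\infty$, in particular to $\N\times F$ and $\Z\times F$ for a finite connected graph $F$. On these strips the cuts used in the proof can be placed along any sequences going to the ends. For $\N\times F$ this gives $\Sigma_\ac(H)\subseteq\Sigma_\ac(H')$ for every $\cR$-limit, which includes the theorem of Last and Simon. For $\Z\times F$ it shows that $\Sigma_\ac$ is constant on almost periodic hulls.

\medskip

The Cayley graph of an infinite finitely generated group has one, two or uncountably many ends. It has two ends exactly if the group is virtually cyclic, and then it grows linearly. If it has one end, then it contains infinitely many disjoint rays \cite{Th92}. In this case, and if there are uncountably many ends, it contains a binary tree by the proof of Lemma~\ref{lem:cuts}. Thus \eqref{eq:LS} holds for all Jacobi operators on the Cayley graph if and only if the group is virtually cyclic.

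\subsection{Chain graphs and sparse trees}
Consider finite graphs joined one after another by single paths, as in \cite{BDE18,BE20}. Such a chain has no two disjoint rays, so \eqref{eq:LS} holds on it. This includes graphs of exponential growth, and the graph of \cite{BDE18} on which the $\cR$-limits miss part of the essential spectrum. The inclusion also holds on the infinite comb, a tree with countably many ends.

\medskip

On the other hand, the sparse trees of \cite{Br07} contain binary trees, although their growth can be arbitrarily close to linear. On them the $\cR$-limits determine the essential spectrum, but \eqref{eq:LS} fails by Theorem~\ref{thm:schr}.

\section{Characterizing the graphs using their ends}
\label{sec:Char}

In this section Theorem~\ref{thm:main} is proven. We first find small cuts in graphs without a binary tree, and then estimate the flow through them.

\subsection{Ends and cuts}
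Fix a root $v_0$ and write $B_r:=B_r(v_0)$. An {\em end} $\omega$ is a decreasing sequence of infinite components $C_r(\omega)$ of $G\setminus B_r$. A ray belongs to $\omega$ if it has a tail in each $C_r(\omega)$. For $D\subseteq V(G)$, let $\partial D$ be the set of all endpoints of edges joining $D$ to its complement.

\medskip

We use Halin's grid theorem \cite{Ha65}, see also \cite[Section~8.2]{Di17}: if an end contains $k$ disjoint rays for every $k$, then the graph contains a subdivision of the hexagonal half-grid. Note that this grid contains a binary tree.

\begin{lemma}\label{lem:cuts}
Suppose that $G$ contains no binary tree. Then $G$ has countably many ends. For each end $\omega$ there are sets $D_n\subseteq V(G)\setminus B_n$ with $\sup_n\sharp\partial D_n<\infty$, each of which contains $C_r(\omega)$ for large $r$.
\end{lemma}

\begin{proof}
Take a spanning tree in which all paths from $v_0$ are ge\-o\-de\-sics. Every end $\omega$ contains a ray of this tree starting at $v_0$, namely a limit of paths to vertices of $C_r(\omega)$. Suppose there were uncountably many such rays. The vertices lying on uncountably many of them form a subtree in which every vertex has a descendant with at least two children. This subtree contains a binary tree, a contradiction.

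\medskip

By Halin's theorem, an end $\omega$ contains at most $k$ disjoint rays for some $k\in\N$. Fix $n$, and suppose that for every $r>n$ there are $k+1$ disjoint paths from $B_n$ to $C_r(\omega)$. Choose such a system with as few vertices as possible. For $n\leq s<r$, its part outside $C_s(\omega)$ consists of disjoint paths with endpoints in $B_s$. It can be replaced by any other such family with the same endpoints. As there are finitely many patterns of endpoints, the size of this part is bounded independently of $r$. A diagonal limit therefore yields $k+1$ disjoint rays in $\omega$, which is impossible.

By Menger's theorem, there are thus $r>n$ and a set $S$ of at most $k$ vertices meeting every path from $B_n$ to $C_r(\omega)$. Let $D_n$ be the component of $G\setminus S$ containing $C_{r'}(\omega)$ for large $r'$. Then $D_n\cap B_n=\emptyset$ and $\sharp\partial D_n\leq k(d+1)$.
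\end{proof}

\subsection{The flow through a cut}
Let $\mathcal H_\ac$ be the absolutely continuous subspace of $H$. If $\partial D$ is finite, then $[H,1_D]$ has finite rank. By Pearson's theorem \cite[Theorem~XI.7]{RS3}, the limit
\[
P(D)\psi:=\lim_{t\to\infty}e^{itH}1_De^{-itH}\psi
\]
exists for all $\psi\in\mathcal H_\ac$. The operator $P(D)$ commutes with $e^{isH}$, and so with all bounded Borel functions of $H$. In particular, it maps $\mathcal H_\ac$ to itself. Passing to the limit, one sees that the $P(D)$ are orthogonal projections on $\mathcal H_\ac$, that they are finitely additive in $D$, and that $P(D\cap D')=P(D)P(D')$. Moreover, $P(V(G))=1$, and $P(D)=0$ for finite $D$ by the Riemann--Lebesgue lemma.

\begin{lemma}\label{lem:flow}
Let $K\subseteq\R$ be compact, and let $\psi$ have the spectral measure $1_K(E)\,dE$. If $\partial D$ is finite and $P(D)\psi=\psi$, then
\[
|K|\leq\|1_D\psi\|^2+2\pi d\,\|a\|_\infty\sum_{x\in\partial D}\mu_x(K).
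\]
\end{lemma}

\begin{proof}
Put $\psi_t:=e^{-itH}\psi$. Then $\|1_D\psi_t\|^2\to\|\psi\|^2=|K|$ as $t\to\infty$, and
\[
\frac{d}{dt}\|1_D\psi_t\|^2=\big\langle\psi_t,i[H,1_D]\psi_t\big\rangle\leq d\,\|a\|_\infty\sum_{x\in\partial D}|\psi_t(x)|^2.
\]
Identify the cyclic subspace of $\psi$ with $L^2(K)$, and let $g_x$ be the projection of $\delta_x$ onto it. This subspace lies in the range of $1_K(H)$, so $\|g_x\|^2\leq\mu_x(K)$. Since $\psi_t(x)=\int_Ke^{-itE}\overline{g_x(E)}\,dE$, Plancherel's theorem gives $\int|\psi_t(x)|^2dt\leq2\pi\mu_x(K)$. Now integrate over $t\geq0$.
\end{proof}

\subsection{Splitting a measure along a binary tree}
Write $m_\mu(z):=\int(E-z)^{-1}d\mu(E)$ for the Borel transform. If $\mu$ is a probability measure on a compact interval $I$, then
\begin{equation}\label{eq:strip}
1/m_\mu(z)=b-z-m_\nu(z),
\end{equation}
where $b\in I$ is the mean of $\mu$ and $\nu$ is a measure on $I$ whose mass is the variance of $\mu$. This is the Schur complement formula for multiplication by $E$ on $L^2(\mu)$ with respect to the constants. If $\mu$ consists of $N$ atoms, then $\nu$ consists of $N-1$ atoms, placed at the zeros of $m_\mu$.

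For a Jacobi operator on a rooted tree, let $m_v$ be the Green function at $v$ of its restriction to $v$ and the descendants of $v$. The same formula gives
\begin{equation}\label{eq:rec}
1/m_v(z)=W(v)-z-\sum_{u\text{ child of }v}a(u,v)^2\,m_u(z).
\end{equation}

\begin{lemma}\label{lem:split}
If $G$ contains a binary tree with root $o$, then there is a Jacobi operator on $G$ whose weights tend to zero at infinity and for which $\mu_o$ is the Lebesgue measure on $[0,1]$.
\end{lemma}

\begin{proof}
Set $a=0$ and $W=0$ on all edges and vertices outside the binary tree. To each vertex $v$ of the tree we assign a compact interval $I_v$ and a probability measure $\rho_v$ on it, starting with the Lebesgue measure on $I_o:=[0,1]$.

Given $\rho_v$, apply \eqref{eq:strip} to it and put $W(v):=b$. If $v$ has one child $u$, let $I_u:=I_v$ and $\nu_u:=\nu$. If $v$ has two children, give each child $u$ one half $I_u$ of $I_v$ and the part $\nu_u$ of $\nu$ on it, assigning an atom at the midpoint to the left half. Write $\nu_u=a(u,v)^2\rho_u$, where $\rho_u$ is arbitrary if $\nu_u=0$. Then
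\[
\sum_{u\text{ child of }v}a(u,v)^2\leq|I_v|^2\leq1.
\]
By K\"onig's lemma, $|I_v|\to0$ as $v$ goes to infinity, so the weights tend to zero.

Both $(m_v)$ and $(m_{\rho_v})$ solve \eqref{eq:rec}, and both are bounded by $1/2$ for $\operatorname{Im}z\geq2$. For such $z$, subtracting the two recursions shows that $s:=\sup_v|m_v(z)-m_{\rho_v}(z)|$ satisfies $s\leq s/4$. Hence $\mu_o=\rho_o$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a)$\Rightarrow$(b): For each end take the sets $D_n$ of Lemma~\ref{lem:cuts}. Pass to a subsequence along which $\partial D_n=\{x_{n,1},\ldots,x_{n,m}\}$ has constant size and each of the sequences $(x_{n,i})_n$ defines an $\cR$-limit. As there are countably many ends, this produces countably many $\cR$-limits $H'_j$. Let $\mu'_j$ be the spectral measures at their roots. Let $S$ be the union of the sets $\Sigma_\ac(H'_j)$ and of a Lebesgue null set, chosen to be a Borel set carrying all $\mu'_j$.

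\medskip

Suppose that $\Sigma_\ac(H)\setminus S$ has positive measure. Then there is $0\neq\varphi\in\mathcal H_\ac$ with $1_S(H)\varphi=0$. Consider the numbers $\|P(C)\varphi\|^2$, where $C$ runs through the infinite components of the graphs $G\setminus B_r$. They are consistent under refinement, so they define a measure of mass $\|\varphi\|^2$ on the space of ends. This space is countable, and hence some end $\omega$ is an atom. Therefore
\[
\varphi':=\lim_{r\to\infty}P(C_r(\omega))\varphi\neq0.
\]
The spectral density $\varrho$ of $\varphi'$ vanishes almost everywhere on $S$. Choose a compact set $K\subseteq\R\setminus S$ with $|K|>0$ on which $\varrho$ is bounded away from zero, and put $\psi:=(1_K\varrho^{-1/2})(H)\varphi'$.

The vector $\psi$ has spectral measure $1_K\,dE$, and $P(D_n)\psi=\psi$ for the sets $D_n$ belonging to $\omega$. We have $\|1_{D_n}\psi\|\to0$. Moreover $\mu_{x_{n,i}}(K)\to0$ for each $i$, since $K$ is closed and $\mu'_j(K)=0$ for all $j$. Lemma~\ref{lem:flow} now gives $|K|=0$, a contradiction.

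\medskip

(b)$\Rightarrow$(c): Take essential closures.

\medskip

(c)$\Rightarrow$(a): It suffices to prove the last assertion of the theorem. Add positive summable weights on all edges of $G$ to the operator of Lemma~\ref{lem:split}. This is a trace class perturbation, so $[0,1]\subseteq\Sigma_\ac(H)$ by the Kato--Rosenblum theorem. The weights still tend to zero, and so every $\cR$-limit is a multiplication operator.
\end{proof}

\section{Proof of Theorem~\ref{thm:schr} for trees}
\label{sec:Trees}

We imitate the small weights of Lemma~\ref{lem:split} by tunnelling between distant vertices. The paths between branching vertices may be arbitrarily long, so the errors of an approximate imitation need not be summable. We therefore solve a finite inverse spectral problem exactly and then pass to a limit.

\subsection{Wells and barriers}
Let $T\subseteq G$ be a binary tree with root $o$. Note that $d\geq3$. Put
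\[
M:=4d,\qquad \eps:=\frac1{7M^2},\qquad \ell_j:=1+\Big\lfloor\frac{j}{2\log_2M}\Big\rfloor,
\]
so that $M^{-2\ell_j}\geq7\eps2^{-j}$. The {\em generation} of a vertex of $T$ is the number of branching vertices among its strict ancestors. By discarding one of the two subtrees at suitable branching vertices, we may assume that generation $j$ consists of $2^j$ paths with at least $\ell_j+2$ vertices each.

Choose a set of {\em wells} in $T$ containing $o$ and all branching vertices. A {\em link} is the path from a well to the nearest well among its strict ancestors. Its generation is that of its lower end, the one farther from $o$. The wells can be chosen so that each link $e$ of generation $j$ has $n_e\in[\ell_j,2\ell_j]$ inner vertices.

\medskip

Fix $p\geq1$. Keep the wells of generation less than $p$, and let $L$ be their number. Below each of the $2^{p-1}$ last branching vertices choose two descending rays in $T$, one through each child. On each ray place $L$ new wells, joined by links with $\ell_p$ inner vertices, and declare these wells and links to be of generation $p$. We obtain a set $X$ of $N:=(2^p+1)L$ wells. The links turn $X$ into a finite tree with root $o$.

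\medskip

Consider $H=A_G+W$, where $W$ is arbitrary on $X$, equals $-\beta_e\leq-M$ on the inner vertices of each link $e$, and equals $-M$ elsewhere. The restriction $H_0$ of $H$ to $G\setminus X$ satisfies $H_0\leq-3d$. For $z\in[-5,5]$ define the $N\times N$ matrix
\[
\Gamma(z):=1_XA_G(z-H_0)^{-1}A_G1_X.
\]
Since $z-H_0\geq d\geq\|A_G\|$, we have $0\leq-\Gamma'(z)\leq1$.

As $G$ is a tree, the only off-diagonal entries of $\Gamma(z)$ are those between the two ends of a link $e$. Such an entry $t_e(z)$ is the matrix element of $(z-H_0)^{-1}$ between the first and the last inner vertex of $e$. It equals the sum of $\prod_w(z-W(w))^{-1}$ over all walks in $G\setminus X$ between these vertices. Hence $t_e(z)$ is positive, decreases strictly in $z$ and in $\beta_e$, and depends on no other parameter. Furthermore,
\begin{equation}\label{eq:tunnel}
\beta_e^{-n_e}\leq t_e(0)\leq t_e(z)\leq(2/\beta_e)^{n_e},\qquad -1\leq z\leq0.
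\end{equation}
The lower bound is the contribution of the shortest walk. For the upper bound, delete the inner vertices of $e$ one after another. This writes $t_e(z)$ as a product of $n_e$ diagonal resolvent entries. By the Schur complement formula, each is at most $\big(\beta_e-1-\frac{d}{3d-1}\big)^{-1}\leq2/\beta_e$.

\medskip

We use $b_x:=W(x)+\Gamma(0)(x,x)$ and $a_e:=t_e(0)$ as coordinates. By \eqref{eq:tunnel}, every point $(b,a)$ of the box
\[
\mathcal P:=[-1,1]^X\times\prod_e\big[0,7\eps2^{-j(e)}\big]\subseteq\R^{2N-1}
\]
corresponds to exactly one choice of the parameters. Here $j(e)$ is the generation of $e$, and $a_e=0$ stands for $\beta_e=\infty$. The walk expansion shows that $\Gamma$ is continuous on all of $\mathcal P$. Note that $|W(x)|\leq2$ for $x\in X$.

\subsection{An inverse problem with two spectra}
For $\tau\in[0,1]$ and $(b,a)\in\mathcal P$ set
\[
F_\tau(z):=W|_X-z+\Gamma(\tau z),\qquad\text{so that}\qquad 1\leq-F_\tau'(z)\leq2.
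\]
Then $F_1(z)^{-1}$ is the compression of $(H-z)^{-1}$ to $X$. On the other hand, $F_0(z)=J-z$, where $J$ is the Jacobi matrix on the finite tree $X$ with potential $b$ and weights $a$. As $\|J\|\leq4$, we have $F_\tau(-5)>0>F_\tau(5)$.

For $Y\subseteq X$, the $k$-th smallest eigenvalue of the submatrix $F_\tau(z)|_Y$ thus has a unique zero $z_k(Y)\in(-5,5)$. We call $z_1(Y)\leq\ldots\leq z_{\sharp Y}(Y)$ the {\em levels} of $Y$. They depend continuously on $(\tau,b,a)$. By Cauchy interlacing, if $Y'$ arises from $Y$ by deleting $r$ wells, then
\begin{equation}\label{eq:inter}
z_k(Y)\leq z_k(Y')\leq z_{k+r}(Y).
\end{equation}
With $h:=\eps/(2N)$, we want to solve the $2N-1$ equations
\begin{equation}\label{eq:target}
z_k(X)=-\eps+(2k-1)h,\qquad z_k(X\setminus\{o\})=-\eps+2kh.
\end{equation}
At each well with two children in $X$, label the two subtrees below it as $Y_-$ and $Y_+$. Call $(\tau,b,a)$ {\em ordered} if $z_{\sharp Y_-}(Y_-)\leq z_1(Y_+)$ at every such well, and {\em strictly ordered} if all these inequalities are strict.

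\begin{lemma}\label{lem:apriori}
Every ordered solution of \eqref{eq:target} is strictly ordered and lies in the interior of $\mathcal P$. For $\tau=0$ this holds even if $b\in\R^X$ and $a\geq0$ are not assumed to lie in $\mathcal P$, the levels of $Y$ being the eigenvalues of $J|_Y$.
\end{lemma}

\begin{proof}
By \eqref{eq:target}, the sets $X$ and $X\setminus\{o\}$ have no common level. So no non-zero vector in the kernel of $F_\tau(z)$ vanishes at $o$. This excludes $a_e=0$, since the wells below $e$ would then decouple. It also excludes a common level $z$ of $Y_-$ and $Y_+$. Indeed, extend non-zero vectors $\varphi_\pm$ in the kernels of $F_\tau(z)|_{Y_\pm}$ by zero. Both $F_\tau(z)\varphi_\pm$ are supported at the branching well, so a non-trivial combination of $\varphi_\pm$ lies in the kernel of $F_\tau(z)$ and vanishes at $o$.

\medskip

By \eqref{eq:inter}, all levels of all subsets lie in $(-\eps,0)$. Applying this to $\{x\}$ and using $b_x=F_\tau(0)(x,x)$ gives $|b_x|\leq2\eps<1$.

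\medskip

For $0\leq j\leq p$, deleting the at most $L$ wells of generation less than $j$ leaves $2^j$ subtrees. Each has at most $(2^{p-j}+1)L$ wells, and on their union $F_\tau$ is a direct sum. By the ordering and \eqref{eq:inter}, the levels of each subtree form a block of consecutive levels of the union. By \eqref{eq:inter} and \eqref{eq:target}, they lie in an interval of length at most
\[
2h\,(2^{p-j}+2)L\leq3\eps2^{-j}.
\]
Now let $Y$ consist of the two ends of a link $e$ of generation $j$. It lies in one of the subtrees for the index $\max\{j-1,0\}$. Hence its levels satisfy $z_2-z_1\leq6\eps2^{-j}$. From $F_\tau(z_1)|_Y\geq0\geq F_\tau(z_2)|_Y$ we get
\[
0\leq F_\tau(z_1)|_Y\leq2(z_2-z_1).
\]
The off-diagonal entry of this matrix is therefore at most $z_2-z_1$. Since $z_1<0$, we conclude that $a_e\leq t_e(\tau z_1)\leq6\eps2^{-j}$.
\end{proof}

\begin{lemma}\label{lem:degree}
For $\tau=1$, the equations \eqref{eq:target} have a solution in the interior of $\mathcal P$.
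\end{lemma}

\begin{proof}
Let $\mathcal U$ be the set of strictly ordered $(\tau,b,a)$ with $(b,a)$ in the interior of $\mathcal P$. It is bounded and relatively open in $[0,1]\times\R^{2N-1}$. Denote its slices by $\mathcal U_\tau$. Let $\Phi_\tau(b,a)\in\R^{2N-1}$ be the list of levels of $X$ and of $X\setminus\{o\}$, and let $y_*$ be the list prescribed in \eqref{eq:target}. By Lemma~\ref{lem:apriori}, $y_*$ is not attained on the relative boundary of $\mathcal U$. Hence the Brouwer degree $\deg(\Phi_\tau,\mathcal U_\tau,y_*)$ does not depend on $\tau$. An injective continuous map has degree $\pm1$ at a point of its image \cite{Ll78}. It thus suffices to show that $\Phi_0$ is injective on $\mathcal U_0$ and attains $y_*$ there.

\medskip

Let $(b,a)\in\mathcal U_0$, and let $Y_x$ consist of $x$ and its descendants in $X$. Consider \eqref{eq:rec} for $J$. By the strict ordering and induction from the leaves, $m_x$ has exactly $\sharp Y_x$ poles, which are the eigenvalues of $J|_{Y_x}$. The list $\Phi_0(b,a)$ determines
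\[
m_o(z)=\det\big(J|_{X\setminus\{o\}}-z\big)\big/\det(J-z).
\]
Next, $m_x$ determines $b_x$ and the sum in \eqref{eq:rec}. If $x$ has two children, the lowest $\sharp Y_-$ poles of this sum belong to $Y_-$ and the others to $Y_+$. So each summand is determined. Since every $m_u$ is the Borel transform of a probability measure, the weights and the functions $m_u$ at the children are determined too. This proves injectivity.

\medskip

The two lists in \eqref{eq:target} interlace strictly. The corresponding quotient $m_o$ is therefore the Borel transform of a probability measure with $N$ atoms. Run the procedure just described on it, using \eqref{eq:strip}. At each $x$ it produces a probability measure with $\sharp Y_x$ atoms. The result is a Jacobi matrix on $X$ with positive weights which is strictly ordered and satisfies \eqref{eq:target}. By Lemma~\ref{lem:apriori}, it belongs to $\mathcal U_0$.
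\end{proof}

\subsection{Bounded barriers}
From now on $\tau=1$, $F:=F_1$, and $W$ is a solution given by Lemma~\ref{lem:degree}.

\begin{lemma}\label{lem:bounded}
There is a constant depending only on $d$ which bounds $\beta_e$ for all links $e$ of generation less than $p$.
\end{lemma}

\begin{proof}
Let $e$ have generation $j<p$, upper end $x$ and lower end $y$. Put $Y:=Y_y$ and $Z:=X\setminus Y$. Then $\sharp Y\geq2^{p-j}L$. For $E\in(-\eps,0)$ and $S\subseteq X$, let $n_S(E)$ be the number of negative eigenvalues of $F(E)|_S$. This is the number of levels of $S$ below $E$. Set
\[
\xi:=n_X-n_{X\setminus\{o\}},\qquad \xi':=n_Z-n_{Z\setminus\{o\}}.
\]
By \eqref{eq:target}, $\xi$ jumps between $0$ and $1$ at $2N-1$ points with spacing $h$. Consider the disjoint open intervals of length $h$ centred at these points. As $\xi'$ has at most $2\sharp Z-1$ jumps, it is constant on at least $2\sharp Y$ of them. Consequently,
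\begin{equation}\label{eq:xi}
\big|\{\xi\neq\xi'\}\big|\geq h\,\sharp Y\geq\eps2^{-j-2}.
\end{equation}

Put $t:=t_e(-\eps)$. Let $g_Y$ be the entry $(y,y)$ of $(F|_Y)^{-1}$, and let $g_Z,g_{Z\setminus\{o\}}$ be the entries $(x,x)$ of the corresponding inverses, where $g_{Z\setminus\{o\}}:=0$ if $x=o$. If the two entries $t_e(E)$ of $F(E)$ are multiplied by $s\in[0,1]$, the determinant becomes
\[
\det F(E)|_Y\;\det F(E)|_Z\;\big(1-s^2t_e(E)^2g_Y(E)g_Z(E)\big).
\]
Suppose that $E$ is not a level of $Y$, $Z$ or $Z\setminus\{o\}$, and that all three functions $g$ have modulus less than $1/t$ at $E$. Then this determinant vanishes for no $s$, and so $n_X=n_Y+n_Z$. Likewise $n_{X\setminus\{o\}}=n_Y+n_{Z\setminus\{o\}}$, and hence $\xi(E)=\xi'(E)$.

Each non-zero function $g$ is a diagonal Green function of $H$ with some wells deleted. It is thus the Borel transform of a probability measure, and the weak $L^1$ bound \cite{Lo46} gives $|\{|g|\geq1/t\}|\leq Ct$ with an absolute constant $C$. Together with \eqref{eq:xi} and \eqref{eq:tunnel}, this yields
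\[
\eps2^{-j-2}\leq3Ct\leq3C(2/\beta_e)^{\ell_j}.
\]
The claim follows because $\ell_j\geq\max\{1,j/(2\log_2M)\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schr} for trees]
Let $W_p$ be the solution for the depth $p$. By Lemma~\ref{lem:bounded}, a subsequence converges pointwise to a bounded potential $W$, and $W\leq-M$ outside the wells. Along it, $A_G+W_p$ converges to $H:=A_G+W$ on finitely supported vectors, and so in the strong resolvent sense. Hence the Green functions $g_p$ at $o$ converge on the upper half-plane to the Green function $g$ of $H$ at $o$.

On $(-\eps,0)$ we have $g_p=\det F|_{X\setminus\{o\}}/\det F$, so that $\arg g_p(E+i0)=\pi\xi(E)$ almost everywhere. As $p\to\infty$, these functions converge weakly to $\pi/2$ on $(-\eps,0)$. The harmonic functions $\arg g_p$ are uniformly bounded and converge to $\arg g$, so their boundary values converge weak-$*$. It follows that $\arg g(E+i0)=\pi/2$ for almost every $E\in(-\eps,0)$. Since $g(E+i0)$ is finite and non-zero almost everywhere, $(-\eps,0)\subseteq\Sigma_\ac(H)$.

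Finally, each generation contains finitely many wells and $\ell_j\to\infty$. So the potential of an $\cR$-limit exceeds $-M$ at no more than one vertex. Every $\cR$-limit is thus a perturbation of rank at most one of an operator bounded above by $E_0:=-3d$. Its spectrum has at most one point above $E_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:schr} for lattices and of Theorem~\ref{thm:hull}}
\label{sec:Lattice}

\subsection{Separable potentials}
For $W:\Z\to[0,12]$ write $H_W:=A_\Z+W$ and $\mu_W:=\frac12(\mu_0+\mu_1)$. All spectral measures of $H_W$ are absolutely continuous with respect to $\mu_W$. The map $W\mapsto\mu_W$ is continuous from the product topology to the weak topology.

For a potential $W^{(1)}(x_1)+\ldots+W^{(n)}(x_n)$ on $\Z^n$, the spectral measure of $\delta_x$ is the convolution of the spectral measures of $\delta_{x_i}$ for $H_{W^{(i)}}$. In particular, the spectrum is purely absolutely continuous as soon as $\mu_{W^{(1)}}*\mu_{W^{(2)}}$ is absolutely continuous.

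\medskip

Fix a continuous $\chi:\R\to[0,1]$. For a finite measure $\nu$ with singular part $\nu_s$, set
\[
\eta_N(\nu):=\sup\big\|(\chi\mu_W-\chi\mu_{W'})*\nu\big\|.
\]
Here $\|\cdot\|$ is the total variation norm, and the supremum runs over all $W,W':\Z\to[0,12]$ which agree on $[-N,N]$. The next lemma says that while one factor is absolutely continuous, the other may be changed arbitrarily far from the origin.

\begin{lemma}\label{lem:conv}
We have $\lim_{N\to\infty}\eta_N(\nu)\leq2\|\nu_s\|$.
\end{lemma}

\begin{proof}
For $f\in C_c(\R)$ the map $W\mapsto(\chi\mu_W)*f$ is continuous from $[0,12]^\Z$ to $L^1(\R)$, by dominated convergence. By approximation, the same holds for $f\in L^1(\R)$. As $[0,12]^\Z$ is compact, the map is uniformly continuous. Take for $f$ the density of $\nu-\nu_s$. The singular part contributes at most $2\|\nu_s\|$.
\end{proof}

Both constructions below produce potentials $W_{-1},W_0,W_1,\ldots$ such that $W_j=W_{j-2}$ on $[-N_j,N_j]$, where $N_j$ increases to infinity. Let $W^{(1)}$ and $W^{(2)}$ be the pointwise limits along odd and even $j$. The measures $\kappa_j:=(\chi\mu_{W_j})*(\chi\mu_{W_{j-1}})$ converge weakly to $\kappa:=(\chi\mu_{W^{(1)}})*(\chi\mu_{W^{(2)}})$, and
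\begin{equation}\label{eq:alt}
\|\kappa_j-\kappa_{j-1}\|\leq\eta_{N_j}\big(\chi\mu_{W_{j-1}}\big).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:schr} for lattices}
In this subsection $\chi$ is positive exactly on $(10,11)$.

\begin{lemma}\label{lem:tail}
Let $W:\Z\to[0,12]$ be supported in $[0,N]$, and let $\delta>0$. Then there is $\widetilde W:\Z\to[0,12]$ with $\|(\chi\mu_{\widetilde W})_s\|\leq\delta$ which agrees with $W$ on $(-\infty,2N]$, and whose support beyond $2N$ consists of points at mutual distance at least $N$.
\end{lemma}

\begin{proof}
The spectrum of $H_W$ in $[10,11]$ consists of finitely many eigenvalues $E_1<\ldots<E_m$. If there are none, take $\widetilde W=W$. Otherwise let $U$ have period $m\ell$, with $U(k\ell)=h_k$ for $1\leq k\leq m$ and $U=0$ outside $\ell\Z$. Its discriminant is
\[
D(E)=\operatorname{tr}\prod_{k=m}^{1}\begin{pmatrix}1&-h_k\\0&1\end{pmatrix}S_E^{\,\ell},\qquad S_E:=\begin{pmatrix}E&-1\\1&0\end{pmatrix}.
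\]
For $E>2$, let $\lambda>1$ be the larger eigenvalue of $S_E$. As $\ell\to\infty$, the matrix $\lambda^{-\ell}S_E^\ell$ tends to a projection of rank one with lower left entry $(E^2-4)^{-1/2}$. With $s_i:=(E_i^2-4)^{1/2}\in(9,11)$, it follows that
\[
\lambda(E_i)^{-m\ell}D(E_i)\longrightarrow\prod_{k=1}^m\Big(1-\frac{h_k}{s_i}\Big),\qquad 1\leq i\leq m,
\]
coefficientwise as polynomials in $h_1,\ldots,h_m$. The limiting map vanishes at $(s_1,\ldots,s_m)$, where its Jacobian is diagonal and invertible. So for some $\ell\geq N$ there are $h_k\in[0,12]$ with $D(E_i)=0$ for all $i$.

Put $\widetilde W:=W+1_{(R,\infty)}U$ with $R\geq2N$. For $E$ in the open set $O:=\{|D|<2\}$, all solutions of $H_{\widetilde W}\psi=E\psi$ are bounded at $+\infty$, so none is subordinate there. The singular spectrum is carried by energies with a solution that is subordinate at both ends \cite{Gi89}. Hence $\mu_{\widetilde W}$ is absolutely continuous on $O$. The closed set $[10,11]\setminus O$ is a null set for $\mu_W$. Its $\mu_{\widetilde W}$-measure is therefore at most $\delta$ if $R$ is large.
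\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schr} for lattices]
First let $n=2$. Start with $W_{-1}=W_0:=10\,\delta_0$, which has the eigenvalue $\sqrt{104}\in(10,11)$. Choose $N_1$ so large that $\chi\mu_W\neq0$ for every $W$ agreeing with $W_0$ on $[-N_1,N_1]$. Given $N_j$, let $W_j$ be obtained from Lemma~\ref{lem:tail}, applied to $1_{[0,N_j]}W_{j-2}$ with $N=N_j$ and $\delta=2^{-j}$. By Lemma~\ref{lem:conv}, we can then choose $N_{j+1}>N_j$ with $\eta_{N_{j+1}}(\chi\mu_{W_j})\leq3\cdot2^{-j}$.

By \eqref{eq:alt}, the measures $\kappa_j$ converge in total variation. Their singular parts have mass at most $2^{-j}$. So $\kappa$ is a non-zero absolutely continuous measure on $[20,22]$, and $\kappa\leq\mu_{W^{(1)}}*\mu_{W^{(2)}}$. The operator $H$ with potential $W^{(1)}(x_1)+W^{(2)}(x_2)$ thus has absolutely continuous spectrum in $[20,22]$.

\medskip

The gaps in the support of $W^{(i)}$ tend to infinity. So each $\cR$-limit of $H_{W^{(i)}}$ has a non-negative potential supported at no more than one site. Its spectrum consists of $[-2,2]$ and at most one eigenvalue. By Theorem~\ref{thm:main}, $H_{W^{(i)}}$ has no absolutely continuous spectrum above $2$.

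An $\cR$-limit of $H$ is separable. One of its factors is an $\cR$-limit of some $H_{W^{(i)}}$, and the other is of the same kind or is a translate of some $H_{W^{(i)}}$. Both factors are bounded above by $14$. To a total energy above $E_0:=16$, both must therefore contribute more than $2$. Above $E_0$, the spectral measures are thus translates of singular measures by a single eigenvalue. This proves the case $n=2$.

\medskip

For $n>2$ add $14\,\delta_0(x_i)$ for $i=3,\ldots,n$. Each new factor has spectrum $[-2,2]\cup\{\theta\}$ with $\theta=\sqrt{200}>14$. In an $\cR$-limit it is translated or replaced by $A_\Z$. Put $E_0:=16+(n-2)\theta$. Since $28+2+(n-3)\theta<E_0$, every new factor must contribute $\theta$ to a total energy above $E_0$. So the claim reduces to the case $n=2$.
\end{proof}

\subsection{Localization with a varying background}
For a potential $W$ on $\Z$ and $k\in\Z$ let
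\[
Q_k(W):=\sup_{f\in C(\R),\,|f|\leq1}\big|\langle\delta_k,f(H_W)\delta_0\rangle\big|,\qquad \Lambda(W):=\sum_{k\in\Z}e^{\sqrt{|k|}}Q_k(W).
\]
Both are lower semicontinuous in $W$ for the product topology. If $\Lambda(W)<\infty$, the orbit $e^{-itH_W}\delta_0$ is precompact, so $\delta_0$ lies in the pure point subspace. As eigenvalues are simple, in this case $Q_k(W)=\sum_\varphi|\varphi(0)\varphi(k)|$, the sum being over an orthonormal basis of eigenfunctions of that subspace.

\medskip

Let $\zeta=(\zeta(k))_{k\in\Z}$ be independent and uniformly distributed in $[0,1]$. We use the Kunz--Souillard bound with a bounded background potential \cite{KS80,DKS83}, see also \cite{DG16}. For each $\delta\in(0,1]$ there are $C,c>0$ such that
\begin{equation}\label{eq:KS}
\E\,Q_k(B+\delta\zeta)\leq Ce^{-c|k|}\qquad\text{for all }B\in[0,1]^\Z,\ k\in\Z.
\end{equation}
This bound is proven there for the eigenfunction correlators of finite intervals, and it passes to $Q_k$ by lower semicontinuity and Fatou's lemma.

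\begin{lemma}\label{lem:usc}
For fixed $\delta\in(0,1]$, the function $B\mapsto\E\,\Lambda(B+\delta\zeta)$ is bounded and upper semicontinuous on $[0,1]^\Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:KS}, the defining series converges uniformly and is bounded by some $C'$. It suffices to treat a single term. Let $B_i\to B$ pointwise, and write $W_i:=B_i+\delta\zeta$ and $W:=B+\delta\zeta$.

Fix $K>0$ and a realization with $\Lambda(W)<\infty$. Consider a subsequence along which $\Lambda(W_i)\leq K$. Choose $\psi_i=f_i(H_{W_i})\delta_0$ with $|f_i|\leq1$ and $|\psi_i(k)|\geq Q_k(W_i)-1/i$. Since $|\psi_i(l)|\leq Ke^{-\sqrt{|l|}}$, a further subsequence converges in norm to some $\psi$. For continuous $g\geq0$, strong convergence gives
\[
\langle\psi,g(H_W)\psi\rangle=\lim_i\langle\psi_i,g(H_{W_i})\psi_i\rangle\leq\langle\delta_0,g(H_W)\delta_0\rangle.
\]
So the spectral measure of $\psi$ is dominated by that of $\delta_0$. Hence $\psi$ lies in the pure point subspace, and $|\langle\varphi,\psi\rangle|\leq|\varphi(0)|$ for each normalized eigenfunction $\varphi$. It follows that $|\psi(k)|\leq Q_k(W)$. We have shown that almost surely
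\[
\limsup_i\,Q_k(W_i)\,1_{\{\Lambda(W_i)\leq K\}}\leq Q_k(W).
\]
As $Q_k\leq1$, the reverse Fatou lemma and Markov's inequality give $\limsup_i\E\,Q_k(W_i)\leq\E\,Q_k(W)+C'/K$. Let $K\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hull}}
The potential is a sum of periodic layers of noise. Each layer vanishes on a very long interval around the origin, which gives (a). This interval is a negligible part of the period, which gives (b).

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
Assume $\eps\leq1$, take $\chi\equiv1$, and put $\eps_j:=2^{-j}\eps/n$. We choose integers $N_1<q_1<N_2<q_2<\ldots$ in this order, with $q_{j-1}$ dividing $q_j$. Let $U_j$ be the random $q_j$-periodic potential which vanishes on $[-N_j,N_j]+q_j\Z$ and whose values on the other residue classes are independent and uniform in $[0,1]$. Different $U_j$ are independent. Set
\[
W_{-1}=W_0:=0,\qquad W_j:=W_{j-2}+\eps_jU_j.
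\]

\textbf{(A) Choice of $N_j$.} Every realization of $W_{j-1}$ is periodic, so $\mu_{W_{j-1}}$ is absolutely continuous. By Lemma~\ref{lem:conv} and dominated convergence, we can choose $N_j$ with
\begin{equation}\label{eq:Nj}
\E\,\eta_{N_j}(\mu_{W_{j-1}})\leq2^{-j}.
\end{equation}

\textbf{(B) Choice of $q_j$.} Let $\omega_j$ be uniform in $\Z/q_j\Z$, and let $\zeta_1,\zeta_2,\ldots$ be copies of $\zeta$. These are independent of each other and of the $U_i$. For $j\geq-1$ put
\[
\widetilde W_j:=W_j(\cdot+\omega_j)+\eps_{j+2}\zeta_{j+2}+\eps_{j+4}\zeta_{j+4}+\ldots,\qquad \Lambda_j:=\E\,\Lambda(\widetilde W_j),
\]
where the first summand is zero for $j\leq0$. By \eqref{eq:KS}, $\Lambda_{-1}$ and $\Lambda_0$ are finite.

Let $q_j\to\infty$ through multiples of $q_{j-1}$, keeping the earlier choices fixed. For fixed $R$, the window $\omega_j+[-R,R]$ avoids $[-N_j,N_j]+q_j\Z$ with probability tending to one. Conditionally on such an $\omega_j$ and on the earlier layers, the values of $U_j$ in this window are independent and uniform. Hence $\widetilde W_j-\eps_{j+2}\zeta_{j+2}$ converges in law on $[0,1]^\Z$ to $\widetilde W_{j-2}-\eps_{j+2}\zeta_{j+2}$. Both are independent of $\zeta_{j+2}$. By Lemma~\ref{lem:usc} with $\delta=\eps_{j+2}$ and the portmanteau theorem, we can choose $q_j$ with
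\begin{equation}\label{eq:qj}
\Lambda_j\leq\Lambda_{j-2}+2^{-j}.
\end{equation}

\textbf{(C) Conclusion.} The limits $W^{(1)}$ and $W^{(2)}$ are uniform, so they are limit-periodic. By \eqref{eq:alt} and \eqref{eq:Nj}, the absolutely continuous measures $\kappa_j$ almost surely converge in total variation. Thus $\mu_{W^{(1)}}*\mu_{W^{(2)}}$ is almost surely absolutely continuous.

Now let $\omega=(\omega_j)_j$ be Haar distributed in $\Omega:=\varprojlim\Z/q_j\Z$. Along odd and even $j$, the potentials $\widetilde W_j$ converge uniformly to elements $W^{(1)}_\omega$ and $W^{(2)}_\omega$ of the two hulls. By \eqref{eq:qj}, lower semicontinuity and Fatou's lemma,
\[
\E\,\Lambda\big(W^{(i)}_\omega\big)\leq\sup_j\Lambda_j<\infty,\qquad i=1,2.
\]
By Fubini's theorem, we can fix a realization of $(U_j)$ such that $\mu_{W^{(1)}}*\mu_{W^{(2)}}$ is absolutely continuous and $\Lambda(W^{(i)}_\omega)<\infty$ for $i=1,2$ and almost every $\omega$. By invariance of the Haar measure, for almost every $\omega$ the latter holds for all translates too. Then both operators $H_{W^{(i)}_\omega}$ have pure point spectrum.

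Define
\[
W(x):=W^{(1)}(x_1)+W^{(2)}(x_2)+\ldots+W^{(2)}(x_n).
\]
This potential is limit-periodic, takes values in $[0,\eps]$ and satisfies (a). Its hull is obtained by giving each of the $n$ summands its own phase in $\Omega$. The Haar measure of the hull is the image of that of $\Omega^n$. For almost all phases, the tensor products of the one-dimensional eigenfunctions form a basis of eigenfunctions of $H'$. Moreover, $\langle\delta_x,e^{-itH'}\delta_0\rangle$ is a product of $n$ one-dimensional matrix elements. The $i$-th of them is bounded, uniformly in $t$, by a constant times $e^{-\sqrt{|x_i|}}$. Since $\sum_i\sqrt{|x_i|}\geq\sqrt{\|x\|_1}$, this proves (b).
\end{proof}

\end{document}
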